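\documentclass[10pt]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\sg}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ptl}{\partial}
\newcommand{\Fh}{\widehat{F}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\area}{area}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperbolic surfaces of class $C^{1,\alpha}$ in $\rr^3$]{Asymptotic curves and rigidity of hyperbolic surfaces \\ of class $C^{1,\alpha}$ in Euclidean space $\rr^3$}
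\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study isometric immersions in $\rr^3$ of class $C^{1,\al}$, $\al>2/3$, of surfaces with Gauss curvature $-1$. We show that, outside a discrete set of branch points of the Gauss map, the surface is doubly foliated by asymptotic curves. After removing also a locally finite family of straight segments, these curves are rectifiable, they form a Chebyshev net whose angle solves the sine-Gordon equation, and the immersion is locally of class $W^{2,1}$. A rigidity result follows: near an unbranched point the immersion is determined by the two asymptotic curves through the point, and it is smooth if they are. This is the counterpart, in constant negative curvature, of the convexity theorem of Borisov and of the developability theorem of De Lellis and Pakzad.
\end{abstract}

\maketitle

\section{Introduction}

The shape of a smooth surface in $\rr^3$ is strongly restricted by its metric, through the equations of Gauss and Codazzi. By the theorem of Nash \cite{Nash} and Kuiper \cite{Kuiper}, these restrictions disappear for surfaces of class $C^1$. A long-standing problem is to decide which of them survive in the classes $C^{1,\al}$, where no second derivatives are available. We refer to Gromov \cite{Gromov} for a broad account.

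For small $\al$ the flexibility of the $C^1$ theory persists. For discs, this was proved by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS} when $\al<1/7$, a range announced by Borisov, by De Lellis, Inauen and Sz\'ekelyhidi \cite{DIS} when $\al<1/5$, and by Cao, Hirsch and Inauen \cite{CHI} when $\al<1/3$.

For $\al>2/3$ the classical picture is known to hold in positive and in zero curvature. Borisov \cite{Borisov} proved that a closed surface of positive curvature is then convex. A short proof, based on a formula for the degree of the Gauss map, was given in \cite{CDS}. De Lellis and Pakzad \cite{DP} proved that a flat surface is developable. The analogous statements for very weak solutions of the Monge--Amp\`ere equation, with positive or vanishing right-hand side, are due to Lewicka and Pakzad \cite{LP}. In negative curvature the classical statement to be recovered is the existence of two families of asymptotic curves, which for curvature $-1$ form a Chebyshev net governed by the sine-Gordon equation. The degree formula of \cite{CDS} is still valid, but it does not produce these curves, and to our knowledge this case has remained open.

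The available results in negative curvature assume either second derivatives or the net itself. Hartman and Wintner \cite{HW} obtained asymptotic coordinates on $C^2$ surfaces. Dorfmeister and Sterling \cite{DS} studied less regular surfaces of curvature $-1$ which are given in such coordinates. Kirchheim \cite[Thm.~2.20]{Kirchheim} analyzed the $W^{2,\infty}$ solutions of $\det D^2\eta=-1$ and showed that their branch points are discrete. Surfaces of class $C^{1,1}$ and curvature $-1$ with branch points, where six or more asymptotic arcs meet, were constructed by Gemmer and Venkataramani \cite{GV} and by Shearman and Venkataramani \cite{SV}. Recently Derfner, Kupferman and Maor \cite{DKM} have proved that the Gauss map of a $W^{2,2}$ isometric immersion of negative curvature is continuous and has a discrete branch set.

In this paper we settle the case of constant negative curvature. Let $M$ be a smooth oriented surface with a metric of curvature $-1$, and let $r:M\to\rr^3$ be an isometric immersion, locally of class $C^{1,\al}$ with $\al>2/3$. We denote its unit normal by $N$. A smooth curve in a smooth surface of curvature $-1$ is asymptotic exactly when
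\[
dN=\pm\,N\times dr
\]
along it. We take this identity, understood in the Riemann--Stieltjes sense, as the definition. Theorems~\ref{thm:net} and \ref{thm:degree} give
\begin{quotation}
Outside a discrete set, $M$ carries two topologically transverse foliations by asymptotic curves. At a point of this set $2m\geq 6$ asymptotic arcs meet, and the Gauss map has local degree $1-m$.
\end{quotation}

The proof starts from the Lax pair of the sine-Gordon equation, which can be written without asymptotic coordinates. We show in Lemma~\ref{lem:flat} that it is flat when $\al>2/3$. The Birkhoff factorization of its parallel frame, which underlies the nonlinear d'Alembert formula of Krichever \cite{Krichever} and Toda \cite{Toda}, then yields two maps which in the smooth case depend on only one asymptotic coordinate each. We observe that their first two Taylor coefficients define $\al$-H\"older maps into the sub-Riemannian Heisenberg group. By a theorem of Z\"ust \cite{Zust} such maps factor through trees. Hence $M$ embeds locally in a product of two trees, and a topological argument produces the net.

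The curves found in this way are not known at first to be rectifiable. However, the area between two curves of one family satisfies a first order equation along them, and this area is monotone. Comparing two such equations we control the length of the curves, and we obtain in Theorem~\ref{thm:main}
\begin{quotation}
Outside a closed set, locally contained in a point and finitely many straight segments, the asymptotic curves form a Lipschitz Chebyshev net whose angle satisfies $\varphi_{uv}=\sin\varphi$, and $r$ is of class $W^{2,1}_{\rm loc}$.
\end{quotation}
From the same equations we deduce in Corollary~\ref{cor:rigid}
\begin{quotation}
Near an unbranched point, $r$ is determined up to a rigid motion by the two curves of the net through the point. If these two curves are smooth, then so is $r$.
\end{quotation}
The Lax pair requires the curvature to be constant. We do not treat variable negative curvature, nor exponents $\al\leq 2/3$.

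The paper has four further sections. Section~\ref{sec:prelim} fixes the notation and recalls the tools. The net is constructed in Section~\ref{sec:net}, and its branch points are related to the Gauss map in Section~\ref{sec:degree}. The regularity and rigidity results are proved in Section~\ref{sec:main}.

\section{Preliminaries}
\label{sec:prelim}

Throughout the paper $M$, $r$ and $N$ are as above, $2/3<\al<1$, and $p:=1/\al$.

\subsection{Young integrals}
\label{sub:young}
We write $|h|_p$ for the $p$-variation seminorm of a path $h$. Let $f$, $h$ be continuous paths of finite $p$-variation in a Banach algebra. Since $p<2$, the Riemann--Stieltjes integral $\int f\,dh$ exists, and on an interval $[s,t]$
\[
\Big|\int_s^t f\,dh-f(s)\,(h(t)-h(s))\Big|\leq C\,|f|_p\,|h|_p.
\]
The product, substitution and chain rules hold, the last one even for maps of class $C^{1,\al}$ because $1+\al>p$. The equation $dY=Y\,dh$ has a unique solution starting at the identity $I$. For bounded $|h|_p$, the $n$-th iterated integral of $h$ is $O(|h|_p^n)$, and $Y$ differs by $O(|h|_p^{n+1})$ from the sum of the iterated integrals of order at most $n$. See \cite{Young} and \cite[Ch.~1--2]{LCL}.

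If a Jordan curve of finite $p$-variation bounds a plane domain, then Green's formula holds for every smooth $1$-form. This follows from \cite[Lemma~2.4]{Zust} after giving the curve an $\al$-H\"older parameterization.

A \emph{Young form} on a disc is a finite sum of terms $f\,dh$ with $f,h\in C^\al$. Its integral over a segment depends continuously on the end points, and its primitive along a segment of length $\de$ has $p$-variation $O(\de^\al)$. Since $\al>1/2$, a $C^\al$ function can be multiplied by a derivative of another one, and the Leibniz rule holds. Thus a Young form is also a distribution. If this distribution vanishes, then so do the integrals over segments, as one sees by averaging over translates.

\subsection{Moving frames}
\label{sub:frames}
For $z\in\cc$ we put
\[
j(z):=\begin{pmatrix}0&z\\ \bar z&0\end{pmatrix},\qquad
\sg:=\begin{pmatrix}1&0\\0&-1\end{pmatrix},
\]
so that
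\begin{equation}
\label{eq:algebra}
\begin{gathered}
j(z)j(w)=\diag(z\bar w,\bar zw),\qquad \tfrac i2\,[j(z),\sg]=j(-iz),\\
e^{i\chi\sg/2}j(z)e^{-i\chi\sg/2}=j(e^{i\chi}z).
\end{gathered}
\end{equation}
Fix $o\in M$ and a smooth positive orthonormal frame $e_1,e_2$ near $o$, with dual frame $\theta_1,\theta_2$. Let $\theta:=\theta_1+i\theta_2$, and let $\omega$ be the real $1$-form such that $d\theta+i\omega\wedge\theta=0$. As the curvature is $-1$, $d\omega$ is the area form. Hence there is a smooth map $G$ into $SU(1,1)$ with
\[
G^{-1}dG=\tfrac12\big(i\omega\sg+j(\theta)\big),\qquad G(o)=I.
\]
The quotient $G_{12}/G_{22}$ is an orientation preserving isometry of a neighborhood of $o$ into the Poincar\'e disc. We use it as a chart, and we denote by $D$ a small closed disc centered at $o$.

We identify $\rr^3$ with the traceless Hermitian matrices, with positive orthonormal basis $j(1),j(i),\sg$. After a rigid motion, the frame $(r_*e_1,r_*e_2,N)$ lifts to a map $\Phi\in C^\al(D,SU(2))$ such that
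\begin{equation}
\label{eq:darboux}
dr=\Phi\,j(\theta)\,\Phi^{-1},\qquad N=\Phi\,\sg\,\Phi^{-1},\qquad \Phi(o)=I.
\end{equation}
Write $\Phi^{-1}d\Phi=\frac i2(\omega'\sg+j(\zeta))$, where $\omega'$ and $\zeta$ are Young forms and $\omega'$ is real. The off-diagonal part of the distributional identity $\Phi^{-1}d(dr)\Phi=0$ is $d\theta+i\omega'\wedge\theta=0$. Therefore $\omega'=\omega$, a fact which goes back to Borisov, see also \cite{DI}, and
\begin{equation}
\label{eq:mc}
\Phi^{-1}d\Phi=\tfrac i2\big(\omega\sg+j(\zeta)\big).
\end{equation}

\subsection{Loops and their factorization}
\label{sub:loops}
Let $\LL$ be the real Banach algebra of the series $g=\sum_{n\in\mathbb Z}g_n\la^n$ with $\|g\|:=\sum 2^{|n|}|g_n|<\infty$, where $g_n$ has the form $\diag(z,\bar z)$ for even $n$ and $j(z)$ for odd $n$. The value and the $\la$-derivative of $g$ at a point of the unit circle are bounded by $\|g\|$. We denote by $\LL_{>0}$, $\LL_{\geq0}$, $\LL_{<0}$, $\LL_{\leq0}$ the subalgebras in which only the indicated powers of $\la$ occur. By the inverse function theorem, every $g$ near $I$ has unique factorizations
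\begin{equation}
\label{eq:birkhoff}
\begin{aligned}
g&=g_+h_-, & g_+&\in I+\LL_{>0}, & h_-&\in\LL_{\leq0},\\
g&=g_-h_+, & g_-&\in I+\LL_{<0}, & h_+&\in\LL_{\geq0},
\end{aligned}
\end{equation}
with factors near $I$, and the factors depend smoothly on $g$. If $\det g=1$, a comparison of powers of $\la$ shows that all factors have determinant $1$. The constant terms of $h_\pm$ then have the form $e^{i\chi\sg/2}$, with $\chi$ real and small.

\subsection{The Heisenberg group and dendrites}
The Heisenberg group $\hh^1$ is $\cc\times\rr$ with the product $(z,t)(z',t')=(z+z',t+t'+\im(z\bar z'))$. Its Carnot--Carath\'eodory distance is left invariant, and the distance from $(z,t)$ to the origin is comparable to $|z|+|t|^{1/2}$.

A \emph{dendrite} is a compact, connected and locally connected metric space containing no simple closed curve. Any two of its points are joined by a unique arc. It has dimension at most one, it has at most countably many ramification points, and each point has arbitrarily small connected open neighborhoods with finite boundary \cite[Ch.~X]{Nadler}. It admits a geodesic metric \cite{MO}, so it can be retracted onto any subcontinuum by a homotopy that moves points along arcs. We shall use the following result.

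\begin{theorem}[{Z\"ust \cite[Thms.~1.1, 1.3 and Lemma~3.2]{Zust}}]
\label{thm:zust}
Let $h:D\to\hh^1$ be $\al$-H\"older for the Carnot--Carath\'eodory distance, with $\al>2/3$. Then the quotient of $D$ obtained by collapsing each connected component of each fiber of $h$ to a point is a dendrite.
\end{theorem}

\subsection{Asymptotic curves}
A curve in $M$ is \emph{asymptotic of sign $\pm$} if $r$ and $N$ have finite $p$-variation along it and satisfy $dN=\pm N\times dr$ in the sense of Young integrals. An \emph{asymptotic rectangle} is a topological embedding $X(u,v)$ of a product of two compact intervals in $M$ such that the \emph{$u$-curves} $X(\cdot,v)$ are asymptotic of sign $-$ and the \emph{$v$-curves} $X(u,\cdot)$ are asymptotic of sign $+$.

\section{The extended frame and the asymptotic net}
\label{sec:net}

Let $P:=(\theta+\zeta)/2$ and $Q:=(\theta-\zeta)/2$, and consider the $\LL$-valued Young form
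\[
\Xi:=\tfrac12\big(i\omega\sg+\la\,j(P)+\la^{-1}j(Q)\big).
\]
For a smooth surface this is the usual Lax pair. In our setting we know that
\begin{equation}
\label{eq:values}
\Xi|_{\la=1}=G^{-1}dG,\qquad \Xi|_{\la=i}=\Phi^{-1}d\Phi,\qquad \ptl_\la\Xi|_{\la=i}=\tfrac12\,j(\theta).
\end{equation}
The last identity is the infinitesimal form of Sym's formula \cite{Sym}. These three facts suffice to integrate $\Xi$. The subdivision argument in the next proof is in the spirit of \cite{FPM}.

\begin{lemma}
\label{lem:flat}
There is a map $F\in C^\al(D,\LL)$ with $F(o)=I$ such that $dF=F\,\Xi$ along every segment. Moreover $\det F=1$, $F|_{\la=1}=G$ and $F|_{\la=i}=\Phi$.
\end{lemma}

\begin{proof}
Solve $dY=Y\,\Xi$ along the boundary of a triangle of diameter at most $\de$, starting from $I$ at a vertex $x$, and let $H\in\LL$ be the final value. By \eqref{eq:values} we have $Y=G(x)^{-1}G$ at $\la=1$ and $Y=\Phi(x)^{-1}\Phi$ at $\la=i$. Hence $H(1)=H(i)=I$. By variation of constants and \eqref{eq:darboux},
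\[
\ptl_\la H(i)=\oint Y\,(\ptl_\la\Xi)\,Y^{-1}\Big|_{\la=i}=\tfrac12\,\Phi(x)^{-1}\Big(\oint dr\Big)\Phi(x)=0.
\]
Since $H(-\la)=\sg H(\la)\sg$, the function $H-I$ has a double zero at $-i$ as well.

On the other hand $H-I=\Pi+O(\de^{3\al})$ in $\LL$, where $\Pi$ is the sum of the first two iterated integrals. Now $\la^2\Pi$ is a polynomial of degree at most $4$. Its value at $1$, and its values and first derivatives at $\pm i$, are $O(\de^{3\al})$. These five data determine it, and so
\[
\|H-I\|\leq C\de^{3\al}.
\]

Let $\eps(\de)$ be the supremum of $\|H-I\|$ over all such triangles. Joining the midpoints of the sides, we write $H$ as a product of four conjugates of holonomies of triangles of diameter at most $\de/2$. The conjugating elements and their inverses have norm at most $1+C\de^\al$. Thus $\eps(\de)\leq 4\,(1+C\de^\al)\,\eps(\de/2)$, and by iteration
\[
\eps(\de)\leq C\,4^n\,\eps(2^{-n}\de)\leq C\,2^{(2-3\al)n}\longrightarrow 0.
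\]
All triangles therefore have trivial holonomy. We define $F(x)$ by solving the equation along the segment from $o$ to $x$. Then $F(x)^{-1}F(y)$ is the transport along $[x,y]$, and the assertions follow.
\end{proof}

We shrink $D$ so that $F$ is close to $I$, and we write as in \eqref{eq:birkhoff}
\[
F=F_+V_-=F_-V_+ .
\]
All four factors are of class $C^\al$. We define $A,B\in C^\al(D,\cc)$ by
\[
F_+=I+\tfrac12\la\,j(A)+\cdots,\qquad F_-=I+\tfrac12\la^{-1}j(B)+\cdots.
\]
Let $a:D\to T$ and $b:D\to T'$ be the quotient maps which collapse the connected components of the fibers of $F_+$ and of $F_-$, respectively. We regard $F_+,A$ also as functions on $T$, and $F_-,B$ as functions on $T'$.

\begin{lemma}
\label{lem:trees}
The spaces $T$ and $T'$ are dendrites, and $(a,b):D\to T\times T'$ is injective. Along every segment of $D$ we have
\begin{equation}
\label{eq:potentials}
dF_+=\tfrac12\la\,F_+\,j(dA),\qquad dF_-=\tfrac12\la^{-1}F_-\,j(dB).
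\end{equation}
\end{lemma}

\begin{proof}
Along a segment,
\[
F_+^{-1}dF_+=V_-\,\Xi\,V_-^{-1}-dV_-\,V_-^{-1}.
\]
The left side contains only positive powers of $\la$, and the right side contains no power above the first. Only the first power remains, which gives the equation for $F_+$.

The coefficient of $\la^2$ in $F_+$ is therefore $\frac14\diag(c,\bar c)$, with $dc=A\,d\bar A$. Put $h:=(A,\im c):D\to\hh^1$. For $x,y\in D$,
\[
h(x)^{-1}h(y)=\Big(A(y)-A(x),\ \im\int_{[x,y]}(A-A(x))\,d\bar A\Big).
\]
The two entries are $O(|x-y|^\al)$ and $O(|x-y|^{2\al})$. Hence $h$ is $\al$-H\"older for the Carnot--Carath\'eodory distance.

The real part of the last integral is $\frac12|A(y)-A(x)|^2$. So if $h(x)=h(y)$, the first two iterated integrals in the expansion of $F_+(x)^{-1}F_+(y)$ vanish, and
\[
\|F_+(x)-F_+(y)\|\leq C\,|x-y|^{3\al}.
\]
A fiber of $h$ is covered by $O(\de^{-2})$ squares of side $\de$. As $3\al>2$, its image under $F_+$ has zero one-dimensional Hausdorff measure. Thus $F_+$ is constant on each component of the fiber. Conversely, $F_+$ determines $h$. The fibers of $F_+$ and of $h$ then have the same components, and $T$ is a dendrite by Theorem~\ref{thm:zust}. Replacing $\la$ by $\la^{-1}$ we obtain the same conclusions for $F_-$ and $T'$.

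The two factorizations show that
\begin{equation}
\label{eq:relation}
\begin{aligned}
F_+(x)=F_+(y)&\iff F(x)^{-1}F(y)\in\LL_{\leq0},\\
F_-(x)=F_-(y)&\iff F(x)^{-1}F(y)\in\LL_{\geq0}.
\end{aligned}
\end{equation}
If both conditions hold, $F(x)^{-1}F(y)$ is independent of $\la$, and hence diagonal. Evaluating at $\la=1$ we see that $G_{12}/G_{22}$ takes the same value at $x$ and $y$. So $x=y$.
\end{proof}

\begin{lemma}
\label{lem:arcs}
Along the arc of $T$ joining $a(x)$ to $a(y)$, the maps $A$ and $F_+$ have $p$-variation at most $C|x-y|^\al$ and satisfy \eqref{eq:potentials}. The same holds for $B$ and $F_-$ along the arcs of $T'$.
\end{lemma}

\begin{proof}
Let $\rho(s,s')$ be the distance between the compact sets $a^{-1}(s)$ and $a^{-1}(s')$. If $s_0,\dots,s_n$ lie in this order on an arc, any segment from $a^{-1}(s_0)$ to $a^{-1}(s_n)$ reaches the intermediate fibers in the same order. Hence
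\[
\sum_k\rho(s_{k-1},s_k)\leq\rho(s_0,s_n).
\]
The increments of $A$ and $F_+$ between $s$ and $s'$ are $O(\rho(s,s')^\al)$, so the bound on the $p$-variation follows. By \eqref{eq:potentials} on a shortest segment between the fibers,
\[
F_+(s')-F_+(s)=\tfrac12\la\,F_+(s)\,j(A(s')-A(s))+O(\rho(s,s')^{2\al}).
\]
For fixed $s$ we have $\rho(s,s')\to0$ as $s'\to s$, because $D$ is compact. By compactness of the arc, there are arbitrarily fine partitions on which $\max_k\rho(s_{k-1},s_k)$ is arbitrarily small. We sum the last identity over them. The total error tends to zero since $2\al>1$.
\end{proof}

The next lemma is purely topological. Related results for closed surfaces in products of curves were obtained by Koyama, Krasinkiewicz and Spie\.z \cite{KKS}.

\begin{lemma}
\label{lem:star}
Let $T,T'$ be dendrites, let $f:D\to T\times T'$ be continuous and injective, and put $(s_0,t_0):=f(o)$. Then there are $m\geq2$, arcs $I_1,\dots,I_m\subset T$ issuing from $s_0$ and otherwise disjoint, and arcs $J_1,\dots,J_m\subset T'$ issuing from $t_0$ and otherwise disjoint, such that
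\[
\Sigma:=\bigcup_{k=1}^m\,(I_k\times J_k)\cup(I_{k+1}\times J_k),\qquad I_{m+1}:=I_1,
\]
is contained in $f(D)$, and $f^{-1}(\Sigma)$ is a neighborhood of $o$.
\end{lemma}

\begin{proof}
Choose connected open neighborhoods $U$ of $s_0$ and $U'$ of $t_0$, with finite boundaries, so that $f(\ptl D)$ lies in
\[
K:=(T\times T')\setminus(U\times U').
\]
Let $S$ be the finite tree spanned by $s_0$ and $\ptl U$. We may assume that $S$ is a union of arcs $I_k$ from $s_0$ to the points $s_k$ of $\ptl U$, disjoint except for $s_0$. Indeed, it is enough to take a point in each edge of $S$ at $s_0$, and to replace $U$ by the component of $s_0$ in the complement of these points. We define $S'$, $J_l$ and $t_l$ in the same way.

Let $R:T\times T'\to S\times S'$ be the product of the retractions along arcs. It is homotopic to the identity through maps that preserve $K$. The set $R(K)=K\cap(S\times S')$ is a complete bipartite graph with vertices $(s_k,t_0)$, $(s_0,t_l)$ and edges
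\[
e_{kl}=(\{s_k\}\times J_l)\cup(I_k\times\{t_l\}).
\]

We claim that the loop $f|_{\ptl D}$ is not null-homologous in $K$. The space $T\times T'$ is contractible and has dimension at most $2$. By the exact sequence of a pair in \v{C}ech cohomology with integer coefficients, $\check H^2$ vanishes on each of its closed subsets, in particular on $K\cup f(D)$. Since $f(D)$ is contractible, the Mayer--Vietoris sequence shows that
\[
\check H^1(K)\longrightarrow\check H^1(K\cap f(D))
\]
is onto. So every map from $K\cap f(D)$ to the circle extends to $K$ up to homotopy. The map $f(x)\mapsto(x-o)/|x-o|$ has degree one on $f|_{\ptl D}$, and the claim follows.

Consequently $R\circ f|_{\ptl D}$ represents a nonzero cycle $\sum n_{kl}\,e_{kl}$ of the graph. Suppose $n_{kl}\neq0$, and let $\pi:S\times S'\to I_k\times J_l$ collapse the other arcs to $s_0$ and $t_0$. The loop $\pi\circ R\circ f|_{\ptl D}$ runs in the boundary of this square with degree $\pm n_{kl}$. Hence $\pi\circ R\circ f$ maps $D$ onto the square. If $(s,t)$ is interior to the square and neither $s$ nor $t$ is a ramification point, then its only preimage under $\pi\circ R$ is $(s,t)$ itself, so that $(s,t)\in f(D)$. Such points are dense in the square, and therefore $I_k\times J_l\subset f(D)$.

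The support of a nonzero cycle contains a simple circuit, here of even length $2m\geq4$. After relabeling, the corresponding squares form the set $\Sigma$. It is a topological disc having $(s_0,t_0)$ as an interior point. By invariance of domain, $f^{-1}(\Sigma)$ is a neighborhood of $o$.
\end{proof}

From now on $f:=(a,b)$. By a \emph{rectangle at $o$} we mean the restriction $X$ of $f^{-1}$ to a product of arcs $I\times J\subset f(D)$ with $a(o)\in I$ and $b(o)\in J$. We parameterize the arcs by real variables $u$, $v$ so that $X(0,0)=o$. On such a rectangle $F_+$ and $A$ depend only on $u$, while $F_-$ and $B$ depend only on $v$.

Let $e^{i\chi\sg/2}$ and $e^{i\chi'\sg/2}$ be the constant terms of $V_-$ and $V_+$. We put
\[
\psi:=\chi-\chi',\qquad \Fh:=F\,e^{-i\chi\sg/2}=F_+W=F_-W'.
\]
Here $W=I+\frac12\la^{-1}j(w)+\cdots$ belongs to $I+\LL_{<0}$, which defines the complex function $w$, and $W'\in\LL_{\geq0}$ has constant term $e^{-i\psi\sg/2}$.

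\begin{lemma}
\label{lem:structure}
Every rectangle $X$ at $o$ is an asymptotic rectangle. Along its coordinate curves $X$, $\Fh$, $\psi$ and $w$ have finite $p$-variation, and
\begin{align}
\label{eq:u}
\Fh^{-1}d\Fh&=\tfrac12\big(\la\,j(dA)-i\,d\psi\,\sg\big), & d\psi&=\im(w\,d\bar A) &&\text{on $u$-curves},\\
\label{eq:v}
\Fh^{-1}d\Fh&=\tfrac12\la^{-1}j(dw), & dw&=e^{i\psi}dB &&\text{on $v$-curves}.
\end{align}
Moreover $\psi(u,0)=\psi(0,v)=0$ and $W(u,0)=I$. For $u<u'$ and $v<v'$,
\begin{equation}
\label{eq:area}
\psi(u',v')-\psi(u',v)-\psi(u,v')+\psi(u,v)=\pm\area X([u,u']\times[v,v']),
\end{equation}
with the plus sign if and only if $X$ preserves the orientation.
\end{lemma}

\begin{proof}
The identity $F_+^{-1}F_-=W(W')^{-1}$ is the second factorization in \eqref{eq:birkhoff}. Hence $W$, $W'$, $\Fh$, $\psi$ and $w$ are smooth functions of the pair $(F_+,F_-)$. By Lemma~\ref{lem:arcs} they have finite $p$-variation along the coordinate curves. If $F_-=I$ then $(W,W')=(I,F_+)$, and if $F_+=I$ then $(W,W')=(F_-,I)$. This gives the values on the axes.

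Along a $u$-curve $F_-$ is constant, so
\[
\Fh^{-1}d\Fh=(W')^{-1}dW'=\tfrac12\la\,W^{-1}j(dA)\,W+W^{-1}dW.
\]
The middle expression has no negative powers of $\la$, and its constant term is $-\frac i2d\psi\,\sg$. The right one has highest term $\frac12\la\,j(dA)$, and its constant term is
\[
\tfrac14\,[j(dA),j(w)]=-\tfrac i2\im(w\,d\bar A)\,\sg.
\]
This proves \eqref{eq:u}. Along a $v$-curve,
\[
\Fh^{-1}d\Fh=W^{-1}dW=\tfrac12\la^{-1}(W')^{-1}j(dB)\,W'+(W')^{-1}dW'.
\]
Only the power $\la^{-1}$ can occur in both expressions, and \eqref{eq:v} follows.

The map $(x,\chi)\mapsto G(x)e^{-i\chi\sg/2}$ is a diffeomorphism onto a neighborhood of $I$ in $SU(1,1)$. Thus $X$ and $\chi$ are smooth functions of $\Fh|_{\la=1}$, and along the coordinate curves
\begin{equation}
\label{eq:gauge}
\Fh^{-1}d\Fh\big|_{\la=1}=\tfrac12\big(i(\omega-d\chi)\sg+j(e^{i\chi}\theta)\big).
\end{equation}
Hence $\omega-d\chi$ equals $-d\psi$ on $u$-curves and vanishes on $v$-curves. We integrate it around $X([u,u']\times[v,v'])$ and apply Green's formula to obtain \eqref{eq:area}.

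Finally, by \eqref{eq:darboux},
\begin{equation}
\label{eq:dr}
dr=\Fh\,j(e^{i\chi}\theta)\,\Fh^{-1}\big|_{\la=i},\qquad N=\Fh\,\sg\,\Fh^{-1}\big|_{\la=i},
\end{equation}
and $N\times dr$ is obtained from $dr$ by replacing $\theta$ with $i\theta$. By \eqref{eq:gauge}, $e^{i\chi}\theta$ equals $dA$ on $u$-curves and $dw$ on $v$-curves. By \eqref{eq:algebra}, \eqref{eq:u} and \eqref{eq:v}, the form $\Fh^{-1}dN\,\Fh$ at $\la=i$ equals $j(-i\,dA)$ and $j(i\,dw)$, respectively. So $dN=-N\times dr$ on $u$-curves and $dN=N\times dr$ on $v$-curves.
\end{proof}

\begin{theorem}
\label{thm:net}
Let $r:M\to\rr^3$ be a $C^{1,\al}$ isometric immersion, $\al>2/3$, of a surface of curvature $-1$. Every $o\in M$ has a neighborhood made of $2m$ asymptotic rectangles, $m=m(o)\geq2$, with disjoint interiors and a common corner at $o$. They are arranged cyclically, and two consecutive ones share a side and form together an asymptotic rectangle.

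The points with $m\geq3$ form a closed discrete set. On its complement the coordinate curves of the rectangles define two topologically transverse foliations.
\end{theorem}

\begin{proof}
The first part follows from Lemmas~\ref{lem:trees}, \ref{lem:star} and \ref{lem:structure}. When $m=2$ the four rectangles form a single one with $o$ in its interior.

A change of base point multiplies $F$ on the left by a constant loop. A change of the frame $e_1,e_2$ multiplies it also on the right by a diagonal matrix independent of $\la$. The conditions on the right of \eqref{eq:relation} are not affected. Hence the small connected sets on which $F_+$ or $F_-$ is constant do not depend on any choice, and the local families of curves agree on overlaps.

These sets also determine $m(o)$: it is the largest number of arcs issuing from $o$, and otherwise disjoint, on which $F_+$ is constant. Every point $x\neq o$ near $o$ is interior to the union of two consecutive rectangles, where the fibers of $a$ are arcs. So $m(x)=2$.
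\end{proof}

We call this structure the \emph{asymptotic net} of $r$, and the points with $m\geq3$ its \emph{branch points}.

\section{Branch points and the Gauss map}
\label{sec:degree}

The branch points can be recognized without knowing the net, by the following result.

\begin{theorem}
\label{thm:degree}
For every $o\in M$ we have $N\neq N(o)$ in a punctured neighborhood of $o$, and the local degree of $N$ at $o$ is $1-m(o)$.
\end{theorem}

For $\la=1$ and $\la=i$ we put $z_\la:=2F_{12}/F_{22}=2\Fh_{12}/\Fh_{22}$. Then $z_1$ is a smooth positive chart of $M$ centered at $o$. By \eqref{eq:darboux}, $z_i$ is the expression of $N$ in a positive stereographic chart of the sphere centered at $N(o)$.

\begin{lemma}
\label{lem:expansion}
Let $X$ be a rectangle at $o$, and let $\de:=|X(u,v)-o|$. At all points of the subrectangle with opposite corners $(0,0)$ and $(u,v)$ we have
\[
z_1=A+B+O(\de^{3\al}),\quad z_i=i(A-B)+O(\de^{3\al}),\quad \psi=\im(\bar AB)+O(\de^{4\al}).
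\]
\end{lemma}

\begin{proof}
On the subrectangle $|A|_p+|B|_p\leq C\de^\al$ by Lemma~\ref{lem:arcs}. Since $\psi$ is a smooth function of $(F_+,F_-)$ which vanishes when either argument is $I$, we get $|\psi|\leq C\de^{2\al}$. By \eqref{eq:area}, $\psi$ is monotone in each variable on the subrectangle, and so are the differences $\psi(u_2,\cdot)-\psi(u_1,\cdot)$. It follows that $e^{i\psi(u_2,\cdot)}-e^{i\psi(u_1,\cdot)}$ has total variation at most $C|\psi(u_2,v')-\psi(u_1,v')|$ between $0$ and $v'$, and it vanishes at $0$. Integrating it against $dB$ and using \eqref{eq:v},
\[
|w(u_2,v')-w(u_1,v')|\leq C\de^\al\,|\psi(u_2,v')-\psi(u_1,v')|.
\]
Thus $w(\cdot,v')-B(v')$ has total variation $O(\de^{3\al})$, and it vanishes at $0$. The formula for $\psi$ now follows from $d\psi=\im(w\,d\bar A)$.

Next we expand $F_+$ in iterated integrals along $u$, and $W$ along $v$, up to order two. The terms of even order are diagonal and those of odd order are off-diagonal. So the diagonal part of $\Fh=F_+W$ is $I+O(\de^{2\al})$, and its off-diagonal part is $\frac12\big(\la\,j(A)+\la^{-1}j(B)\big)+O(\de^{3\al})$. This gives the other two formulas.
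\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $x=X(u,v)\neq o$ lie in one of the $2m$ rectangles with a corner at $o$, parameterized so that $u,v\geq0$, and let $\de:=|x-o|$ be small. By Lemma~\ref{lem:expansion}, $|A+B|$ is comparable to $\de$ at $x$.

Between the points $X(u,0)$ and $X(0,v)$, the increment of $z_1$ has modulus $|A-B|+O(\de^{3\al})$ and that of $z_i$ has modulus $|A+B|+O(\de^{3\al})$. The H\"older continuity of $N$ yields $\de\leq C(|A-B|+\de^{3\al})^\al$. Since $3\al>1/\al$,
\[
|A-B|\geq c\,\de^{1/\al}.
\]
Hence $Z:=(A-B)/(A+B)$ is continuous and nonzero in a punctured neighborhood of $o$, and $z_i/z_1=iZ\,(1+\mathrm{o}(1))$ as $x\to o$. In particular $N(x)\neq N(o)$. Furthermore
\[
\im Z=-\frac{2\im(\bar AB)}{|A+B|^2}=-\frac{2\psi}{|A+B|^2}+O(\de^{4\al-2}).
\]
The error is negligible with respect to $|Z|\geq c\,\de^{1/\al-1}$, because $4\al-2>2/3$ and $1/\al-1<1/2$. So $Z$ avoids the positive imaginary axis where $\psi\geq0$, and the negative one where $\psi\leq0$. On the sides $v=0$ we have $Z=1$, and on the sides $u=0$ we have $Z=-1$.

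We go once around $o$ in the positive sense, crossing each rectangle once. If we enter a rectangle through $v=0$, then $X$ preserves the orientation and $\psi\geq0$ by \eqref{eq:area}. Thus $Z$ goes from $1$ to $-1$ and its argument decreases by $\pi$. If we enter through $u=0$, then $\psi\leq0$, $Z$ goes from $-1$ to $1$, and the argument again decreases by $\pi$. Hence $Z$ has winding number $-m$, and $z_i$ has winding number $1-m$.
\end{proof}

\section{Regularity and rigidity of $C^{1,\alpha}$ hyperbolic surfaces}
\label{sec:main}

We now show that the net is a Chebyshev net.

\begin{theorem}
\label{thm:main}
Let $r:M\to\rr^3$ be a $C^{1,\al}$ isometric immersion, $\al>2/3$, of a surface of curvature $-1$. There is a closed set $E\subset M$, locally contained in the union of a point and finitely many geodesic arcs which $r$ maps onto straight segments, with the following property. Every point of $M\setminus E$ is interior to a positively oriented asymptotic rectangle $X$ such that
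\begin{enumerate}
\item $X$ and $N\circ X$ are Lipschitz;
\item almost everywhere $|X_u|=|X_v|=1$, and the angle $\varphi$ from $X_u$ to $X_v$ lies in $(0,\pi)$;
\item $\varphi_{uv}=\sin\varphi$ in the sense of distributions.
\end{enumerate}
Moreover, $r\in W^{2,1}_{\rm loc}(M\setminus E,\rr^3)$.
\end{theorem}

\begin{proof}
Let $E$ be the set of points which are not interior to a rectangle satisfying (1)--(3) and on whose interior $r\in W^{2,1}_{\rm loc}$. It is closed. By Theorem~\ref{thm:net}, a punctured neighborhood of any $o\in M$ is covered by the interiors of finitely many rectangles at $o$. Let $X$ be one of them, positively oriented. It is enough to show that, in its interior, $E$ is contained in at most one $u$-curve and one $v$-curve, which are geodesic arcs mapped onto straight segments.

For an interval $L=[v,v']$ we put
\[
\beta_L(u):=w(u,v')-w(u,v),\qquad \mu_L(u):=\psi(u,v')-\psi(u,v).
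\]
The function $\mu_L$ is continuous and strictly increasing by \eqref{eq:area}, and \eqref{eq:u} gives
\begin{equation}
\label{eq:monotone}
d\mu_L=\im(\beta_L\,d\bar A).
\end{equation}
We call a value $u$ \emph{degenerate} if all the vectors $\beta_L(u)$ lie on one real line through the origin.

\emph{Step 1: there is at most one degenerate value, and its $v$-curve is straight.} If $u_0$ is degenerate, then $w(u_0,v)=s(v)\,e$ with $|e|=1$ and $s$ real. By \eqref{eq:v},
\[
\Fh(u_0,v)=\Fh(u_0,0)\,\exp\big(\tfrac12\la^{-1}s(v)\,j(e)\big).
\]
Taking $\la=1$ we see that $X(u_0,\cdot)$ runs in a geodesic, on which $s$ is an arc-length coordinate. As $X$ is injective, $s$ is strictly monotone. The exponential commutes with $j(e)$, so by \eqref{eq:dr} $dr$ has constant direction along the curve. Hence its image is a straight segment.

For any $u_1\neq u_0$ we have $dw(u_1,\cdot)=e^{i\kappa}e\,ds$, where $\kappa:=\psi(u_1,\cdot)-\psi(u_0,\cdot)$ is continuous and strictly monotone by \eqref{eq:area}. In the parameter $s$, the plane curve $w(u_1,\cdot)$ is of class $C^1$ and its tangent turns. So $u_1$ is not degenerate.

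\emph{Step 2: $A$ is rectifiable near any other value $u_1$.} Choose $L$ and $L'$ so that $\beta_L(u_1)$ and $\beta_{L'}(u_1)$ are linearly independent over $\rr$. For $u$ near $u_1$ the real linear map
\[
z\mapsto\big(\im(\beta_L(u)\bar z),\ \im(\beta_{L'}(u)\bar z)\big)
\]
is invertible, and its inverse is continuous and has finite $p$-variation in $u$. By \eqref{eq:monotone} and the substitution rule,
\[
dA=c\,d\mu_L+c'\,d\mu_{L'}
\]
with continuous coefficients $c$, $c'$. Since $\mu_L$ and $\mu_{L'}$ are monotone, $A$ has bounded variation near $u_1$.

The function $A$ is not constant on any interval. Otherwise, by Lemma~\ref{lem:arcs}, $F_+$ would be constant on a connected set on which $a$ is not. We may therefore take the arc-length of $A$ as the parameter $u$. By \eqref{eq:monotone}, the unit vector $A'(u)$ satisfies almost everywhere
\[
\im\big(\beta_L(u)\overline{A'(u)}\big)\geq0,\qquad \im\big(\beta_{L'}(u)\overline{A'(u)}\big)\geq0.
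\]
For $u$ close to $u_1$ these inequalities confine $A'(u)$ to a fixed arc of the unit circle of length less than $\pi$. So $A'=e^{-i\varphi_1}$, where $\varphi_1(u)$ is measurable and has oscillation less than $\pi$.

The algebraic identities in Lemma~\ref{lem:structure} are symmetric under the exchange of $(\la,u,A,\chi)$ with $(\la^{-1},v,B,\chi')$, which replaces $\psi$ by $-\psi$. Steps 1 and 2 therefore apply to the other family. Near every value $v_1$, with at most one exception whose $u$-curve is straight, we can parameterize $B$ by arc-length. Then $B'=e^{i\varphi_2}$, where $\varphi_2(v)$ has oscillation less than $\pi$.

\emph{Step 3: the sine-Gordon equation.} We work in a small rectangle around such an interior point $(u_1,v_1)$, in the arc-length parameters. By \eqref{eq:potentials}, $F_+$ and $F_-$ are Lipschitz. Hence so are $\Fh$, $\psi$, $\chi$, $X$ and $N\circ X$, and (1) holds.

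By \eqref{eq:u}, \eqref{eq:v} and \eqref{eq:gauge}, the form $e^{i\chi}\theta$ takes the values $A'$ on $X_u$ and $e^{i\psi}B'$ on $X_v$. Thus $|X_u|=|X_v|=1$, and
\begin{equation}
\label{eq:angle}
\varphi=\varphi_1(u)+\varphi_2(v)+\psi(u,v)+2\pi n(u,v)
\end{equation}
almost everywhere, where $n$ takes integer values. From \eqref{eq:u} and \eqref{eq:v} we also get
\[
\psi_{uv}=\im\big(e^{i\psi}B'\,\overline{A'}\big)=\sin\varphi .
\]
This is nonnegative by \eqref{eq:area}, so that we may take $\varphi\in[0,\pi]$.

We shrink the rectangle until the oscillations of $\varphi_1+\psi$ and of $\varphi_2+\psi$ are less than $\pi$. As the oscillation of $\varphi$ is at most $\pi$, \eqref{eq:angle} shows that $n$ is essentially constant on almost every coordinate line. Hence $n$ is constant and $\varphi_{uv}=\psi_{uv}=\sin\varphi$, which is (3).

Suppose $\sin\varphi=0$ on a set of positive measure. By Fubini's theorem, this set contains the four vertices of arbitrarily small nondegenerate coordinate rectangles, at which \eqref{eq:angle} holds. The left side of \eqref{eq:area} is then an integer multiple of $\pi$, while the right side is small and positive. This contradiction completes the proof of (2).

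\emph{Step 4: second derivatives.} The map $X$ is a Lipschitz homeomorphism whose Jacobian $\sin\varphi$ is positive almost everywhere. In particular it has finite distortion. By a theorem of Hencl and Koskela \cite{HK}, the inverse of a planar $W^{1,1}_{\rm loc}$ homeomorphism of finite distortion is of class $W^{1,1}_{\rm loc}$. By \eqref{eq:dr}, the first derivatives of $r$ are compositions of Lipschitz functions of $(u,v)$ with $X^{-1}$. Therefore they belong to $W^{1,1}_{\rm loc}$, and $X(u_1,v_1)\notin E$.
\end{proof}

\begin{corollary}[Rigidity]
\label{cor:rigid}
Let $r:M\to\rr^3$ be a $C^{1,\al}$ isometric immersion, $\al>2/3$, of a surface of curvature $-1$. Assume that $o$ is not a branch point, as is the case if $N$ is injective near $o$. Let $\gamma_-,\gamma_+\subset M$ be the curves of the asymptotic net through $o$, of signs $-$ and $+$.
\begin{enumerate}
\item If $\tilde r$ is another such immersion, unbranched at $o$ and with the same curves $\gamma_-$ and $\gamma_+$, then $\tilde r$ and $r$ differ near $o$ by a rigid motion.
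\item If $\gamma_-$ and $\gamma_+$ are regular $C^\infty$ arcs near $o$, then $r$ is of class $C^\infty$ near $o$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $N$ is injective near $o$, its local degree is $\pm1$, and $m(o)=2$ by Theorem~\ref{thm:degree}.

Take a positively oriented rectangle at $o$ with $o$ in its interior, so that $\gamma_-=X(\cdot,0)$ and $\gamma_+=X(0,\cdot)$. On these curves $\psi=0$. By \eqref{eq:u}, \eqref{eq:v} and \eqref{eq:gauge}, $\chi$ is the integral of $\omega$ along them from $o$, and $A$ and $B$ are the integrals of $e^{i\chi}\theta$. Thus $A$ and $B$ depend only on the two curves and on the metric. They determine $F_\pm$ by \eqref{eq:potentials}, and hence $\Fh$ on the whole rectangle. In turn $\Fh$ determines $X$, $\chi$ and, by \eqref{eq:dr}, the differential of $r$. If $r$ and $\tilde r$ are both normalized as in \eqref{eq:darboux}, we get $dr=d\tilde r$ near $o$. This proves (1).

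In case (2), $A$ and $B$ are smooth in the arc-length parameters. Then $\Fh$, $X$ and $N\circ X$ are smooth, and $\sin\varphi=\psi_{uv}\geq0$ as in Step 3. Suppose $\sin\varphi(0,0)=0$. This is an interior minimum, so $\sin\varphi=O(u^2+v^2)$ and $X_v=\eps X_u+O(u^2+v^2)$ for some $\eps=\pm1$. Along $t\mapsto X(t,-\eps t)$ the speed is then $O(t^2)$, while
\[
\frac{dN}{dt}=-N\times(r_u+\eps\,r_v)
\]
has modulus $2$ at $t=0$. So $N$ changes by at least $t$ between points at distance $O(t^3)$, which contradicts $\al>1/3$. Hence $X$ is a diffeomorphism near $(0,0)$, and $r$ is smooth by \eqref{eq:dr}.
\end{proof}

\begin{remark}
Branch points cannot be excluded, and $W^{2,1}_{\rm loc}$ cannot be replaced by $C^2$ in Theorem~\ref{thm:main}. Shearman and Venkataramani \cite{SV} assemble $C^{1,1}$ surfaces of curvature $-1$ from any number $2m\geq4$ of smooth sectors bounded by asymptotic curves, across which the second derivatives may jump. By Theorem~\ref{thm:net}, the pattern of these examples is the only possible one in the class $C^{1,\al}$, $\al>2/3$.
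\end{remark}

\begin{remark}
The same method describes the very weak solutions $\eta\in C^{1,\al}$, $\al>2/3$, of $\det D^2\eta=-1$ in a plane domain, and no loops are needed. Identify $\rr^2$ with $\cc$, and put $A:=(z+i\nabla\eta)/2$, $B:=(z-i\nabla\eta)/2$. Both maps have vanishing distributional Jacobian. So the Young forms $\im(A\,d\bar A)$ and $\im(B\,d\bar B)$ have local primitives, and $A$, $B$ lift to $\al$-H\"older maps into $\hh^1$. Since $z=A+B$, Theorem~\ref{thm:zust} and Lemma~\ref{lem:star} apply. Hence, outside a discrete set, there are local topological coordinates $(u,v)$ in which d'Alembert's formula holds:
\[
z=A(u)+B(v),\qquad \nabla\eta=-i\,\big(A(u)-B(v)\big).
\]
\end{remark}

\end{document}
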